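\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Err}{\mathfrak{E}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
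\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Multi-solitons with arbitrary velocities for the energy critical wave equation in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any finite number of distinct subluminal velocities, we construct a solution of the focusing quintic wave equation on $\R^{3+1}$ that decomposes, as $t\to\infty$, into ground states moving with these velocities and no radiation.
The solitons concentrate at a rate $t^{-2\nu}$, where $\nu$ solves an explicit eigenvalue problem.
Earlier radiationless examples, due to Kadar, required special velocities.

More generally, we show that the same eigenvalue problem is necessary and sufficient for the existence of a radiationless multi-soliton with power law scales, within a class of solutions obeying pointwise bounds.
In this class, convergent scales occur for every number $K\geq4$ of solitons, and never for $K=2,3$.
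\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider real solutions of the energy critical wave equation
\begin{equation}\label{eq:main}
\Box\phi:=(-\partial_t^2+\Delta)\phi=-\phi^5,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
Its ground states, with both signs and at all scales, are
\begin{equation}\label{eq:W}
W_q(y)=q\big(|y|^2+q^4/3\big)^{-1/2}=q^{-1}W(y/q^2),\qquad W:=W_1,\quad q\in\R\setminus\{0\}.
\end{equation}
The scale of $W_q$ is $q^2$. Since $W_q\sim q/|y|$ at infinity, we call $q$ the \emph{charge}.
A \emph{pure multi-soliton} is a solution whose distance, in the energy space, from a sum of boosted ground states with distinct velocities tends to zero as $t\to\infty$.
The scales and centres may depend on time, but there is no outgoing radiation.

The Coulomb tail of $W$ makes such solutions hard to produce.
Kadar \cite{Kad24b} found the first ones, for special velocities. We remove the restriction on the velocities, and we identify which power laws the charges can follow.

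\begin{theorem}[Rough form of Theorems \ref{thm:existence}, \ref{thm:necessity} and \ref{thm:config}]\label{thm:rough}\ \\
a) For every $K\geq2$ and all distinct velocities $v_1,\dots,v_K$ with $|v_a|<1$, equation \eqref{eq:main} has a pure multi-soliton with these velocities. All its solitons are positive, and their scales are comparable to $t^{-2\nu}$ for an exponent $\nu>0$ determined by the velocities.\\
b) Let $\nu>-1/2$ and $c_a\neq0$. Among solutions with a pointwise controlled remainder, a pure multi-soliton whose charges behave like $c_a\tau^{-\nu}$ in proper time $\tau$ exists if and only if
\begin{equation}\label{eq:balance}
\sum_{b\neq a}\frac{e^{-\nu\theta_{ab}}}{\sinh\theta_{ab}}\,c_b=\nu c_a\qquad\text{for all }a,
\end{equation}
where $\theta_{ab}$ is the relative rapidity of $v_a$ and $v_b$.\\
c) In the same class, pure $K$-solitons whose scales have positive limits exist for every $K\geq4$, and do not exist for $K=2,3$.
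\end{theorem}

\paragraph{Overview of the introduction:}
Section \ref{sec:previous} compares this with the literature, and Section \ref{sec:heuristic} explains where \eqref{eq:balance} comes from.
Precise statements and a description of the proofs are in Section \ref{sec:theorems}, followed by an outline in Section \ref{sec:outline}.

\subsection{Previous works}\label{sec:previous}

\paragraph{Multi-solitons in higher dimensions}
In dimension 5, Martel and Merle \cite{MM16} constructed pure multi-solitons with collinear velocities, and Yuan \cite{Yua19} treated small non-collinear ones.
Arbitrary velocities, signs and limiting scales were reached in \cite{MM25}, and a classification in the collinear case is in \cite{MM26}.
In dimension 4 there are multi-solitons made of excited states, which decay faster than the ground state \cite{Yua21}.

\paragraph{Multi-solitons in dimension 3}
It was conjectured in \cite{MM16} that the analogous solutions do not exist in dimension 3.
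Kadar \cite{Kad24b}, building on \cite{Kad24a}, disproved this. His pure multi-solitons have convergent scales, and he makes two assumptions.
The first, \emph{admissibility}, is \eqref{eq:balance} with $\nu=0$.
The second, \emph{strong admissibility}, asks that an infinite sequence of determinants be nonzero.
He verifies both for a configuration of four collinear solitons, checking finitely many of the determinants numerically.
For general velocities, the solutions of \cite{Kad24b} carry outgoing radiation.
Kadar conjectures that admissibility is necessary for convergent scales \cite[Conjecture 1.2]{Kad24b}, and leaves open whether pure multi-solitons with non-convergent scales exist.
As far as we know, his are the only earlier pure multi-solitons of \eqref{eq:main} made of ground states.

\paragraph{Concentrating solitons}
A single ground state accompanied by radiation can have a power law scale \cite{DK13}.
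Pure multi-bubbles concentrating at fixed points are known in dimension 5 \cite{JM20,JZZ26} and, for symmetric configurations, in dimension 4 \cite{GJZ26}.
In these works, as here, the interaction selects the rate.
For \eqref{eq:main}, Kadar \cite{Kad26} constructed finite time singularities in which several ground states approach one point along timelike rays, with a common power law scale.
Chen, Holmer and Shen \cite{CHS26} constructed a pure concentric two-bubble from a sign-changing stationary state.
Neither result concerns ground states that separate as $t\to\infty$.

\subsection{Heuristic}\label{sec:heuristic}

Nothing in this subsection is used in the proofs.
Let $(\tau,y)$ be the rest frame of one soliton and $r=|y|$.
Seen from far away, the soliton is a point source of charge $q(\tau)$.
If there is no outgoing radiation, its field is the advanced potential
\[
\frac{q(\tau+r)}{r}=\frac{q(\tau)}{r}+q'(\tau)+O(r).
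\]
The other solitons add their own advanced potentials to the constant term.
Now $(\Delta+5W^4)u=0$ has no smooth solution with a nonzero limit at infinity, so a soliton cannot sit in a constant background. The total constant term must vanish:
\begin{equation}\label{eq:K}
(\K q)_a(\tau):=q_a'(\tau)+\sum_{b\neq a}\frac{q_b(e^{\theta_{ab}}\tau)}{\tau\sinh\theta_{ab}}=0 .
\end{equation}
This system is linear in the charges, and its power law solutions are described by \eqref{eq:balance}.
Constant charges need a determinant to vanish. Once $\nu$ is free, the Perron--Frobenius theorem gives a solution for all velocities.
The natural small parameter is the ratio $t^{-1-2\nu}$ of scale to distance, whence the range $\nu>-1/2$.
The matrix in \eqref{eq:balance} is a hyperbolic space analogue of the one that determines the spectrum of finitely many point interactions \cite[Chapter II.1]{AGHH}.

\subsection{Main theorems and ideas of the proof}\label{sec:theorems}

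Let $K\geq2$ and let $v_1,\dots,v_K\in\R^3$ be distinct, with $|v_a|<1$.
Put $\gamma_a=(1-|v_a|^2)^{-1/2}$, and let $L_a$ be the matrix that is $\gamma_a$ on $\R v_a$ and the identity on $v_a^\perp$.
The rest frames and the relative rapidities $\theta_{ab}>0$ are given by
\begin{equation}\label{eq:frames}
\tau_a=\gamma_a(t-v_a\cdot x),\qquad y_a=L_a(x-v_at),\qquad \cosh\theta_{ab}=\gamma_a\gamma_b(1-v_a\cdot v_b).
\end{equation}
For $z\in\mathbb C$, let $\A(z)$ be the $K\times K$ matrix with zero diagonal and with $\A(z)_{ab}=e^{-z\theta_{ab}}/\sinh\theta_{ab}$ for $a\neq b$.

\begin{definition}
A \emph{configuration} $(\nu,v,c)$ consists of such velocities, a number $\nu>-1/2$ and a vector $c\in(\R\setminus\{0\})^K$.
It is \emph{balanced} if $\A(\nu)c=\nu c$.
\end{definition}

We next describe the class of functions in Theorem \ref{thm:rough}b).
Fix a smooth $\bar\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and a small $\kappa>0$ as in Section \ref{sec:geometry}.

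\begin{definition}\label{def:tame}
A continuous function $\phi$ on $\{t\geq T\}$ is \emph{tame} for $(\nu,v,c)$ if
\begin{equation}\label{eq:decomp}
\phi=\sum_a\bar\chi\Big(\frac{|\tilde y_a|}{\kappa\tau_a}\Big)W_{q_a(\tau_a)}(\tilde y_a)+h,\qquad \tilde y_a=y_a-\xi_a(\tau_a),
\end{equation}
where the $a$-th term is zero outside $\{|y_a|<\tau_a\}$, and the following hold. The functions $q_a,\xi_a$ are $C^2$, and
\begin{equation}\label{eq:tamepar}
\tau^\nu q_a(\tau)\to c_a,\qquad |q_a^{(j)}|\lesssim\tau^{-\nu-j},\qquad|\xi_a^{(j)}|\lesssim\tau^{-2\nu-j}\qquad(j=1,2).
\end{equation}
The remainder satisfies $(h,\partial_th)\in C([T,\infty);\dot H^1\times L^2)$ and
\begin{equation}\label{eq:tameh}
|h|\lesssim t^{-1-\nu},\qquad \lim_{t\to\infty}\norm{(h,\partial_th)(t)}_{\dot H^1\times L^2}=0 .
\end{equation}
\end{definition}

The pointwise bound in \eqref{eq:tameh} is the size of the tail of one soliton at the position of another. The limit says that there is no outgoing radiation.

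\subsubsection{Existence}

Set $\ell(t)=t^{-2\nu}$ if $\nu\neq0$, and $\ell(t)=\log t$ if $\nu=0$.

\begin{theorem}\label{thm:existence}
Let $(\nu,v,c)$ be balanced. There are $T>0$, vectors $d_a\in\R^3$ and a tame solution $\phi$ of \eqref{eq:main} on $\{t\geq T\}$ such that, with
\[
S_a(t,x)=W_{c_a(t/\gamma_a)^{-\nu}}\big(L_a(x-v_at-d_a\ell(t))\big),
\]
we have for every $\epsilon>0$
\begin{equation}\label{eq:rate}
\Big\lVert\nabla\Big(\phi-\sum_aS_a\Big)(t)\Big\rVert_{L^2}+\Big\lVert\Big(\partial_t\phi+\sum_av_a\cdot\nabla S_a\Big)(t)\Big\rVert_{L^2}\lesssim_\epsilon t^{-1/2-\nu+\epsilon}.
\end{equation}
\end{theorem}

\begin{remark}
The vectors $d_a$ are explicit, see \eqref{eq:newton}.
For $\nu=0$, the theorem gives the conclusion of \cite[Theorem 1.1c]{Kad24b} for every admissible configuration. Neither strong admissibility nor a numerical computation is needed.
\end{remark}

\paragraph{Ideas of the proof}
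We keep the two-step plan of \cite{Kad24b}. First we build an ansatz with an error of arbitrarily fast polynomial decay. Then we correct it, using a linear estimate that loses a fixed power of $t$.

The ansatz is obtained by alternating between an elliptic problem at each soliton and the flat wave equation between the solitons. This alternation also comes from \cite{Kad24b}, where it is traced to Hintz \cite{Hin23}.
The new point is to perturb around a power law solution of \eqref{eq:K}, and to invert $\K$ on spaces of symbols. A zero of $\det(\A(z)-z)$ then costs only an arbitrarily small power of $t$, so no non-resonance condition appears.

In the linear estimate, we use a foliation that is flat in each rest frame, as in \cite{Kad24b}.
The multiplier interpolates between the velocities, as in \cite{CM14,MM16}, and has a local dilation part, as in \cite{JM20}.
We impose no orthogonality conditions and use no conservation laws for the zero modes.
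The reason is that, after balancing, the linearised potential differs from that of the modulated solitons by only $O(t^{-2})$. It then suffices to add $t^{-2}\norm{\psi}_{L^2}^2$ to the energy.
We prove a weighted estimate for test functions and conclude by duality, in the manner of Carleman estimates. This replaces the usual topological argument for the unstable modes.

\subsubsection{Necessity}

\begin{theorem}\label{thm:necessity}
Let $\phi$ be tame for a configuration $(\nu,v,c)$. Suppose that the distribution $\Box\phi+\phi^5$ is a function bounded by $Ct^{-3-\nu-\epsilon}$ for some $\epsilon>0$.
Then $(\nu,v,c)$ is balanced.
\end{theorem}

For $\nu=0$ this proves \cite[Conjecture 1.2]{Kad24b}, with the modulation understood as in \eqref{eq:tamepar} and the absence of radiation as in \eqref{eq:tameh}.
The proof passes to a scaling limit, in which the solitons become the point sources of Section \ref{sec:heuristic}.

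\begin{remark}
The non-existence statements in this paper concern tame solutions only. We do not know whether the pointwise hypotheses can be dropped.
The supercritical equations treated in \cite{Kad24b} are not considered here.
\end{remark}

\subsubsection{Balanced configurations}

\begin{theorem}\label{thm:config}\ \\
a) For any distinct velocities there is a balanced configuration with all $c_a>0$. Its exponent $\nu$ is positive and unique, and $c$ is unique up to a positive factor.\\
b) If $K=2$ and $\sinh\theta_{12}>2e^{\theta_{12}/2}$, there is also a balanced configuration with $c_1=-c_2$ and $-1/2<\nu<0$.\\
c) Balanced configurations with $\nu=0$ exist for some velocities if and only if $K\geq4$.
\end{theorem}

For example, two equal solitons concentrate at the rate given by $\nu e^{\nu\theta_{12}}\sinh\theta_{12}=1$, while the solitons in b) expand.
Theorem \ref{thm:rough} is the combination of the last three theorems.

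\subsection{Outline of the paper}\label{sec:outline}
Section \ref{sec:notation} fixes notation. The ansatz is constructed in Section \ref{sec:ansatz}, and the linear estimate is proved in Section \ref{sec:linear}.
Section \ref{sec:nonlinear} completes the proof of Theorem \ref{thm:existence}.
Section \ref{sec:balance}, which proves Theorems \ref{thm:necessity} and \ref{thm:config}, is independent of Sections \ref{sec:ansatz}--\ref{sec:nonlinear}.

\section{Geometric set up and notation}\label{sec:notation}

Fix a configuration $(\nu,v,c)$. All functions are considered for large $t$ or large $\tau$, and the threshold may be increased finitely many times.
In a computation near the $a$-th soliton we often drop the index $a$. Then $\nabla,\Delta$ act in $y=y_a$, and $\partial_\tau$ is taken at fixed $y$.

\subsection{Geometry}\label{sec:geometry}

Let $r_a=|y_a|$ and $\C_a(\kappa)=\{r_a<\kappa\tau_a\}$. On the \emph{ray} $\{y_a=0\}$ we have
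\begin{equation}\label{eq:ray}
\tau_b=\tau_a\cosh\theta_{ab},\qquad r_b=\tau_a\sinh\theta_{ab}.
\end{equation}
Fix $\kappa<1/10$ so small that the closures of the cones $\C_a:=\C_a(8\kappa)$ meet only at the origin.
Let $\chi_a=\bar\chi(r_a/\kappa\tau_a)$ and $\tilde\chi_a=\bar\chi(r_a/3\kappa\tau_a)$ in $\C_a$, extended by zero. We use the weights
\[
R=t+|x|,\qquad\delta=R^{-1-2\nu},\qquad\omega=\delta+\min_a r_a/R .
\]
Thus $\delta$ is a negative power of $R$, and $\delta\leq\omega\lesssim1$.
By homogeneity, $\tau_a+r_a\approx R$ on $\{t\geq0\}$, and $\tau_a\approx t\approx R$ in $\C_a$.
We regularise $r_a$ at the scale of the soliton by setting
\[
\varrho_a=\big(r_a^2+\tau_a^{-4\nu}\bar\chi(r_a\tau_a^{2\nu})\big)^{1/2}\ \text{ in }\C_a,\qquad\varrho_a=r_a\ \text{ elsewhere}.
\]
Then $\varrho_a\approx R\omega$ in $\C_a$, and $\varrho_a=r_a$ outside the \emph{core} $\{r_a\leq2\tau_a^{-2\nu}\}\cap\C_a$. In the core, $\omega\approx\delta$.

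\subsection{Analytic notation}

\begin{definition}
A smooth function $f$ belongs to $\U^{\alpha,\beta}$ if, for all $a$, all $j,k\geq0$ and all $\epsilon>0$,
\begin{equation}\label{eq:symbol}
|\partial_{\tau_a}^j\nabla_{y_a}^kf|\lesssim R^{\epsilon}\,R^{-1-\nu}\delta^\alpha\omega^{-\beta}\,R^{-j}(R\omega)^{-k}\qquad\text{outside }\bigcup_{b\neq a}\C_b(\kappa/2).
\end{equation}
The space $\F^{\alpha,\beta}$ is defined in the same way, with $R^{-3-\nu}$ in place of $R^{-1-\nu}$.
A function $g(\tau)$ belongs to $\T^\alpha$ if $|g^{(j)}|\lesssim\tau^{\epsilon-j-(1+2\nu)\alpha}$ for all $j\geq0$ and $\epsilon>0$.
\end{definition}

We use $\U$ for solutions and $\F$ for error terms. We say that a membership holds \emph{in $\C_a$} if \eqref{eq:symbol} holds there.
For $f$ defined in $\C_a$, put
\[
\D_af:=\Box(\chi_af)-\chi_a\Delta_{y_a}f=-\chi_a\partial_{\tau_a}^2f+[\Box,\chi_a]f .
\]
The following rules are immediate from the Leibniz rule and from $R^{-4-4\nu}=R^{-2}\delta^2$.
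\begin{itemize}
\item $\U^{\alpha+1,\beta+1}\subset\U^{\alpha,\beta}\subset\U^{\alpha,\beta+1}$, and likewise for $\F$.
\item A product of five functions $f_i\in\U^{\alpha_i,\beta_i}$ lies in $\F^{2+\sum\alpha_i,\,\sum\beta_i}$.
\item $\Box:\U^{\alpha,\beta}\to\F^{\alpha,\beta+2}$ and $\D_a:\U^{\alpha,\beta}\to\F^{\alpha,\beta}$.
\item Where $\omega\approx1$, the index $\beta$ is irrelevant. In the cores, $(\alpha,\beta)$ and $(\alpha+1,\beta+1)$ are equivalent.
\end{itemize}
We also use the interior gradient estimate on concentric balls in $\R^3$ \cite[Theorem 3.9]{GT}:
\begin{equation}\label{eq:grad}
\sup_{B_{\rho/2}}|\nabla f|\lesssim\rho^{-1}\sup_{B_\rho}|f|+\rho\sup_{B_\rho}|\Delta f| .
\end{equation}

\subsection{Eigenvalues and kernel elements}

Let $\Lop=\Delta+5W^4$ and $\Lambda W=\frac12W+y\cdot\nabla W$. We quote two standard facts, see \cite{DM08,DKM16}.
First, the kernel of $\Lop$ in $\dot H^1$ is spanned by $\Lambda W$ and the $\partial_iW$.
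Second, $\Lop$ has exactly one positive eigenvalue $e_0^2$. It is simple, and its $L^2$-normalised eigenfunction $Y$ is smooth and decays exponentially with its derivatives. In particular,
\begin{equation}\label{eq:spectral}
\int|\nabla f|^2-5W^4f^2\geq-e_0^2\Big(\int fY\Big)^2,\qquad f\in H^1(\R^3).
\end{equation}
From \eqref{eq:W}, by the divergence theorem and scaling,
\begin{equation}\label{eq:integrals}
\int W_q^5=4\pi q,\qquad\int5W^4\Lambda W=-2\pi,\qquad\int\partial_iW_q\,\partial_jW_q=\mass\,\delta_{ij},
\end{equation}
where $\mass>0$ does not depend on $q$.

\section{Ansatz}\label{sec:ansatz}

In Sections \ref{sec:ansatz}--\ref{sec:nonlinear} the configuration is balanced. Put $q_a^0(\tau)=c_a\tau^{-\nu}$, so that $\K q^0=0$, with $\K$ defined in \eqref{eq:K}. Let
\[
g_a(\tau)=\nabla_{y_a}\sum_{b\neq a}\frac{q_b^0(\tau_b+r_b)}{r_b}\bigg|_{\tau_a=\tau,\ y_a=0}=g_a(1)\tau^{-2-\nu}.
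\]
Since $\ell''$ is a nonzero multiple of $t^{-2-2\nu}$, there is a unique $d_a\in\R^3$ such that
\begin{equation}\label{eq:newton}
\xi_a^0(\tau):=L_ad_a\,\ell(\gamma_a\tau)\qquad\text{solves}\qquad\mass\,(\xi_a^0)''=4\pi q_a^0g_a .
\end{equation}

\begin{theorem}\label{thm:ansatz}
There is $C_*$, depending only on the configuration, with the following property.
For every $N$ there is a smooth function $\bar\phi$ of the form \eqref{eq:decomp}, with parameters $q_a,\xi_a$ and remainder $\bar h$, such that for large $t$ and every $\epsilon>0$
\begin{gather}
q_a-q_a^0\in\tau^{-\nu}\T^1,\qquad\xi_a-\xi_a^0\in\tau\T^2,\label{eq:an1}\\
|\bar h|\leq C_*R^{-1-\nu},\qquad|\partial_{t,x}\bar h|\lesssim R^{-2-\nu+\epsilon},\label{eq:an2}\\
|\bar h|\leq C_*\tau_a^{-2-\nu}\big(\tau_a^{-2\nu}+|\tilde y_a|\big)\quad\text{for }|\tilde y_a|\leq\kappa\tau_a,\label{eq:an3}\\
|\Box\bar\phi+\bar\phi^5|+|\nabla_x(\Box\bar\phi+\bar\phi^5)|\lesssim R^{-N}.\label{eq:an4}
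\end{gather}
\end{theorem}

It will matter in Section \ref{sec:linear} that \eqref{eq:an3} has no $\epsilon$ loss and that $C_*$ is independent of $N$.

\subsection{Set up}

We work in coordinates that keep the solitons on the rays. For $\xi_a\in\tau\T^1$, define $\Phi_\xi$ by
\[
(\tau_a,y_a)\mapsto(\tau_a,y_a+\tilde\chi_a\xi_a(\tau_a))\quad\text{in }\C_a,
\]
and as the identity elsewhere. It is a diffeomorphism at late times.
Define the operator $B_\xi$ by $(\Box+B_\xi)(f\circ\Phi_\xi)=(\Box f)\circ\Phi_\xi$. In $\C_a(3\kappa)$,
\begin{equation}\label{eq:B}
B_\xi=\xi''\cdot\nabla+2\xi'\cdot\nabla\partial_\tau-(\xi'\cdot\nabla)^2 .
\end{equation}
In the rest of $\C_a$ we have $\omega\approx1$, and the coefficients of $B_\xi$ are given by the chain rule in terms of the first two derivatives of $\tilde\chi_a\xi_a$.
Using $\delta\leq\omega$, we get for $\eta_a\in\tau\T^\alpha$ with $\alpha\geq1$
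\begin{equation}\label{eq:Bmap}
B_\xi:\U^{\alpha',\beta}\to\F^{\alpha'+1,\beta+1},\qquad B_{\xi+\eta}-B_\xi:\U^{\alpha',\beta}\to\F^{\alpha'+\alpha,\beta+1}.
\end{equation}

A \emph{state} is a triple $(q,\xi,h)$ with $q_a-q_a^0\in\tau^{-\nu}\T^1$, $\xi_a\in\tau\T^1$ and $h\in\U^{0,-1}$. To a state we associate
\[
Q_a=W_{q_a(\tau_a)}(y_a),\qquad w=\sum_a\chi_aQ_a+h,\qquad\Err=(\Box+B_\xi)w+w^5 .
\]
Since $\Delta Q_a=-Q_a^5$,
\begin{equation}\label{eq:Err}
\Err=\Box h+\sum_a\D_aQ_a+B_\xi w+\mathcal N,\qquad\mathcal N:=w^5-\sum_a\chi_aQ_a^5 .
\end{equation}
By \eqref{eq:W}, in $\C_a$ we have $Q_a\in\U^{0,1}$ and, for $p_a\in\tau^{-\nu}\T^\alpha$ with $\alpha\geq1$,
\begin{equation}\label{eq:tails}
Q_a-\frac{q_a}{\varrho_a}\in\U^{2,3},\qquad W_{q_a+p_a}(y_a)-Q_a-\frac{p_a}{\varrho_a}\in\U^{\alpha+2,3}.
\end{equation}
Each term in the expansion of $\mathcal N$ either contains a factor $h$ or is supported where $\omega\approx1$.
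Hence $\mathcal N\in\F^{2,3}$. For the same reason, if we add such a $p$ to $q$ and an element of $\U^{\alpha,-1}$ to $h$, then
\begin{equation}\label{eq:deltaN}
w\text{ changes by an element of }\U^{\alpha,1},\qquad\mathcal N\text{ changes by an element of }\F^{\alpha+2,3}.
\end{equation}

The force that an error $f$ exerts on the $a$-th soliton is
\[
\Pi_a[f](\tau)=\int_{\tau_a=\tau}\chi_af\,\nabla Q_a\dd y .
\]
We have $|\nabla Q_a|\lesssim\tau^{-\nu}\varrho^{-2}$, $\int\chi_a\varrho^{-4}\dd y\lesssim\tau^{2\nu}$ and $\int\chi_a\varrho^{-2}\dd y\lesssim\tau$. Differentiating under the integral sign, we obtain
\begin{equation}\label{eq:Pi}
\Pi_a:\F^{\alpha,2}\to\tau^{-1}\T^\alpha,\qquad\Pi_a:\F^{\alpha,0}\to\tau^{-1}\T^{\alpha+1}.
\end{equation}
Also, $\Pi_a$ annihilates functions that are even in $y_a$.

\begin{lemma}[Changing the paths]\label{lem:path}
Let $\alpha\geq1$ and $\eta_a\in\tau\T^\alpha$. Replacing $\xi$ by $\xi+\eta$ in a state changes $\Err$ by a function $f\in\F^{\alpha,2}$ with $\Pi_a[f]-\mass\eta_a''\in\tau^{-1}\T^{\alpha+1}$.
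\end{lemma}

\begin{proof}
We have $f=(B_{\xi+\eta}-B_\xi)w\in\F^{\alpha,2}$ by \eqref{eq:Bmap}.
In $\C_a$, the part $w-Q_a\in\U^{0,-1}$ contributes an element of $\F^{\alpha,0}$, which is acceptable by \eqref{eq:Pi}.
The last term of \eqref{eq:B} maps $Q_a$ to an even function. There remains
\[
\int\chi_a\big(\eta''\cdot\nabla Q+2\eta'\cdot\nabla\partial_\tau Q\big)\nabla Q\dd y .
\]
Without the cutoff, this equals $\frac{\mathrm d}{\mathrm d\tau}(\mass\eta')=\mass\eta''$, by radial symmetry and \eqref{eq:integrals}.
The cutoff changes it by an element of $\tau^{-1}\T^{\alpha+1}$, because $\int(1-\chi_a)|\nabla Q|^2\dd y\in\T^1$ and $\int(1-\chi_a)\nabla\partial_\tau Q\cdot\nabla Q\dd y\in\tau^{-1}\T^1$.
\end{proof}

\subsection{Model operators}

The first lemma describes the advanced field of point sources on the rays, with its Coulomb singularities removed.

\begin{lemma}\label{lem:point}
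For $\alpha\geq0$ and $p_a\in\tau^{-\nu}\T^\alpha$, let
\[
\hh[p]=\sum_a\frac{p_a(\tau_a+\varrho_a)-\chi_ap_a(\tau_a)}{\varrho_a}.
\]
Then $\hh[p]\in\U^{\alpha,0}$, $\hh[p]-(\K p)_a(\tau_a)\in\U^{\alpha,-1}$ in $\C_a$, and
\begin{equation}\label{eq:point}
\Box\hh[p]+\sum_a\D_a(p_a/\varrho_a)\in\F^{\alpha+1,2}.
\end{equation}
\end{lemma}

\begin{proof}
Outside $\C_b(\kappa/2)$, the $b$-th term is $O(R^{\epsilon-1-\nu}\delta^\alpha)$, and every derivative gains $R^{-1}$.
So in $\C_a$, $a\neq b$, it differs by an element of $\U^{\alpha,-1}$ from its value on the ray. By \eqref{eq:ray}, this value is the $b$-th term of \eqref{eq:K}.
For the $a$-th term, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\frac{p(\tau+\varrho)-p(\tau)}{\varrho}-p'(\tau)=\varrho\int_0^1(1-\sigma)p''(\tau+\sigma\varrho)\dd\sigma\in\U^{\alpha,-1}\quad\text{in }\C_a .
\end{equation}
This proves the first two claims.
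The $a$-th summand of \eqref{eq:point} equals $\Box\big(p(\tau+\varrho)/\varrho\big)-\chi_a\Delta(p/\varrho)$, which vanishes outside the core.
In the core it equals
\[
\Box\frac{p(\tau+\varrho)-p(\tau)}{\varrho}-\partial_\tau^2\frac p\varrho .
\]
By \eqref{eq:taylor} this is in $\F^{\alpha,1}$, which in the core is the same as $\F^{\alpha+1,2}$.
\end{proof}

\begin{lemma}\label{lem:K}
For any $f_a\in\tau^{-1-\nu}\T^\alpha$ there are $p_a\in\tau^{-\nu}\T^\alpha$ with $\K p=f$ for large $\tau$.
\end{lemma}

\begin{proof}
Cut $f$ off so that it vanishes for small $\tau$, and let $m=\nu+(1+2\nu)\alpha$.
The Mellin transform $\hat f(z)=\int_0^\infty\tau^zf(\tau)\dd\tau$ is holomorphic for $\operatorname{Re}z<m$. It decays rapidly on vertical lines, locally uniformly in $\operatorname{Re}z$.
In the strip $m-1\leq\operatorname{Re}z\leq m$, the matrix $\A(z)$ is bounded. So $\A(z)-z$ has a bounded inverse there for large $|z|$, and its determinant has finitely many zeros in the strip.
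In particular there is $m_1<m$ such that it has none with $m_1<\operatorname{Re}z<m$. Set
\[
p(\tau)=\frac1{2\pi i}\int_{\operatorname{Re}z=m'}\tau^{-z}(\A(z)-z)^{-1}\hat f(z)\dd z,\qquad m_1<m'<m .
\]
This is real and, by Cauchy's theorem, independent of $m'$. Hence $|p^{(j)}|\lesssim\tau^{-m'-j}$ for every $m'<m$.
Since $\K(\tau^{-z}e)=\tau^{-z-1}(\A(z)-z)e$ for constant vectors $e$, Mellin inversion gives $\K p=f$.
\end{proof}

Next we solve the flat wave equation with a source that has no extra growth at the rays.

\begin{lemma}\label{lem:flat}
Let $\alpha\geq0$ and $G\in\F^{\alpha,0}$. There are $u\in\U^{\alpha,0}$ and $f_a\in\tau^{-1-\nu}\T^\alpha$ such that $\Box u=-G$ for large $t$, and $u-f_a(\tau_a)\in\U^{\alpha,-1}$ in $\C_a$.
\end{lemma}

\begin{proof}
Cut $G$ off so that it vanishes for small $t$. Let $m=3+\nu+(1+2\nu)\alpha-\epsilon$, with $\epsilon$ so small that $m>2$. We take $u=\mathcal GG$, where
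\[
\mathcal GG(t,x)=\frac1{4\pi}\int_{\R^3}G(t+|x'|,x+x')\frac{\dd x'}{|x'|}
\]
is the advanced solution operator. It is Lorentz invariant and commutes with translations.
Write $G=G_0+\sum_aG_a$ with $G_a=\chi_aG$.

We have $|\partial^kG_0|\lesssim R^{-m-k}$. For $t\geq0$, the weight $R$ at the point of integration is $\gtrsim R(t,x)+|x'|$. Thus $|\partial^k\mathcal GG_0|\lesssim R^{2-m-k}$.

For $u_a=\mathcal GG_a$ we use the $a$-th rest frame. A point $(\tau',y')\in\supp G_a$ on the future light cone of $(\tau,y)$ satisfies $|\tau'-(\tau+r)|\leq|y'|\leq2\kappa\tau'$.
So $\tau'\approx\tau+r$ and $|y'|\lesssim\tau+r$, and therefore
\[
|\partial_\tau^ju_a|\lesssim(\tau+r)^{2-m-j}\qquad\text{on }\{\tau+r>0\}.
\]
Spatial derivatives are recovered from $\Delta\partial_\tau^ju_a=\partial_\tau^{j+2}u_a-\partial_\tau^jG_a$.
At a point with $t$ large, apply \eqref{eq:grad} on a ball whose radius is a small multiple of $R$. This gives the case $k=1$ of
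\begin{equation}\label{eq:ua}
|\partial_\tau^j\nabla^ku_a|\lesssim R^{1-m-j}\varrho_a^{1-k},\qquad k\geq1 .
\end{equation}
The other cases follow by induction on $k$, applying \eqref{eq:grad} on balls whose radius is a small multiple of $\varrho_a$, and using $|\partial_\tau^j\nabla^kG_a|\lesssim R^{-m-j}\varrho_a^{-k}$.

Outside $\C_a(\kappa/2)$ we have $\varrho_a\approx R$, so there every derivative of $u_a$ gains $R^{-1}$.
Hence $u\in\U^{\alpha,0}$, and $u$ itself satisfies \eqref{eq:ua} in $\C_a$. Take $f_a=u|_{y_a=0}$ and apply the mean value theorem in $y_a$.
\end{proof}

Finally we invert $\Lop$. If logarithmic growth is allowed, the scaling mode is not an obstruction.

\begin{lemma}\label{lem:L}
There is a linear map $\Lop^{-1}$, defined on smooth $f$ for which the norms $[f]_k=\sum_{i\leq k}\sup\jp y^{2+i}|\nabla^if|$ are finite, such that
\[
\Lop\Lop^{-1}f=f-\mass^{-1}\Big(\int f\nabla W\Big)\cdot\nabla W,\qquad|\nabla^k\Lop^{-1}f|\lesssim_k[f]_k\,\jp y^{-k}\log(2+|y|).
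\]
\end{lemma}

\begin{proof}
Subtracting the projection, we may assume that $\int f\nabla W=0$. The function
\[
u_0(y)=-\frac1{4\pi}\int\Big(\frac1{|y-y'|}-\frac1{|y'|}\Big)f(y')\dd y'
\]
solves $\Delta u_0=f$. Splitting the integral at $|y'|=2|y|$ gives $|u_0|\lesssim[f]_0\log(2+|y|)$.
By \eqref{eq:integrals} there is a unique constant $b=O([f]_0)$ such that $g=5W^4(u_0+b)$ is orthogonal to $\Lambda W$. Moreover,
\[
\int g\,\partial_iW=-\int u_0\,\Delta\partial_iW=-\int f\,\partial_iW=0,
\]
with no boundary terms because $\partial_iW=O(|y|^{-2})$.
We have $g\in L^{6/5}\cap L^\infty$, and $L^{6/5}\subset\dot H^{-1}$.
The operator $\Lop:\dot H^1\to\dot H^{-1}$ is a symmetric compact perturbation of an isomorphism, and $g$ is orthogonal to its kernel.
So $\Lop u_1=-g$ has a unique solution in the orthogonal complement of the kernel, and $\norm{u_1}_{L^6}\lesssim[f]_0$.
Then $\norm{\Delta u_1}_{L^6}\lesssim[f]_0$, and local elliptic estimates give $|u_1|\lesssim[f]_0$.
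Set $\Lop^{-1}f=u_0+b+u_1$. The derivative bounds follow by induction from \eqref{eq:grad}, on balls of radius comparable to $\jp y$.
\end{proof}

\subsection{Starting conditions}

Call a state \emph{prepared at order $\alpha$} if $\Err\in\F^{\alpha,2}$ and $\Pi_a[\Err]\in\tau^{-1}\T^{\alpha+1}$ for all $a$.

\begin{prop}\label{prop:start}
The triple $(q^0,\xi^0,h^0)$ with $h^0=\hh[q^0]$ is a state, and it is prepared at order $1$. Moreover,
\begin{equation}\label{eq:sharp}
|h^0|\lesssim R^{-1-\nu}\omega,\qquad|\chi_a\Err|\lesssim R^{-3-\nu}\delta\,\omega^{-2}.
\end{equation}
\end{prop}

\begin{proof}
Since $\K q^0=0$, Lemma \ref{lem:point} gives $h^0\in\U^{0,-1}$. This is where the balancing condition enters.
Let $\Err_0$ be the error of the state $(q^0,0,h^0)$.
By \eqref{eq:Err}, \eqref{eq:tails} and \eqref{eq:point}, $\Err_0\in\F^{1,2}+\F^{2,3}=\F^{1,2}$.

We compute $\Pi_a[\Err_0]$. In $\C_a$, the function $h^0$ is the sum of a radial function and the free wave $\sum_{b\neq a}q_b^0(\tau_b+r_b)/r_b$.
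So $\Box h^0+\D_aQ_a$ is radial there, and $h^0=g_a\cdot y+(\text{radial})$ modulo $\U^{0,-2}$. It follows that, in $\C_a$,
\[
\Err_0=5\chi_a^4Q_a^4\,g_a\cdot y+(\text{radial})\qquad\text{modulo }\F^{2,2}.
\]
By \eqref{eq:Pi} and \eqref{eq:integrals}, modulo $\tau^{-1}\T^2$ we have
\[
\Pi_a[\Err_0]=\int(g_a\cdot y)\nabla(Q_a^5)\dd y=-4\pi q_a^0g_a .
\]
Now Lemma \ref{lem:path}, with $\eta=\xi^0$, and \eqref{eq:newton} show that $(q^0,\xi^0,h^0)$ is prepared at order $1$.

The functions $q^0$, $(\xi^0)'$ and $(\xi^0)''$ are exact powers of $\tau$, and on $\supp\chi_a$ the operator \eqref{eq:B} does not involve the undifferentiated $\xi^0$.
Hence the bounds above for $h^0$ and $\chi_a\Err$ hold with $\epsilon=0$. This is \eqref{eq:sharp}.
\end{proof}

\subsection{Improvements}

\begin{prop}\label{prop:improve}
Let $\alpha\geq1$. A state prepared at order $\alpha$ can be turned into a state prepared at order $\alpha+1$ by adding
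\[
p_a\in\tau^{-\nu}\T^\alpha\ \text{ to }q_a,\qquad\eta_a\in\tau\T^{\alpha+1}\ \text{ to }\xi_a,\qquad h_1+h_2\ \text{ to }h,
\]
where $h_1\in\U^{\alpha,0}$ and $h_2\in\U^{\alpha,-1}$. If $\alpha=1$ and the state is that of Proposition \ref{prop:start}, then $|h_1|\lesssim R^{-1-\nu}\omega$.
\end{prop}

\begin{proof}
\emph{Step 1: at the solitons.}
Near the $a$-th ray put $\bar y=y/q(\tau)^2$ and $f(\tau,\bar y)=(\chi_a\Err)(\tau,y)$.
We have $\omega\approx\delta\jp{\bar y}$ and $\tau\partial_\tau|_{\bar y}=\tau\partial_\tau|_y+2(\tau q'/q)\,y\cdot\nabla$. Hence
\[
[(\tau\partial_\tau)^jf(\tau,\cdot)]_k\lesssim\tau^{\epsilon-3-\nu-(1+2\nu)(\alpha-2)} .
\]
Let $u_a=-q^4(\Lop^{-1}f)(\tau,\bar y)$. As $q^4\approx R^2\delta^2$, Lemma \ref{lem:L} gives $u_a\in\U^{\alpha,0}$ in $\C_a$, and
\[
(\Delta+5Q_a^4)u_a=-\chi_a\Err+\mass^{-1}\Pi_a[\Err]\cdot\nabla Q_a .
\]
The last term is in $\F^{\alpha+1,2}$, because the state is prepared.
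If \eqref{eq:sharp} holds, then $|u_a|\lesssim R^{-1-\nu}\delta\log(2+\omega/\delta)\lesssim R^{-1-\nu}\omega$ in $\C_a$.

Add $h_1=\sum\chi_au_a\in\U^{\alpha,0}\subset\U^{0,-1}$ to $h$. The error changes by
\[
\sum_a\chi_a(\Delta+5Q_a^4)u_a+\sum_a\D_au_a+B_\xi h_1+\Big((w+h_1)^5-w^5-\sum_a5\chi_aQ_a^4u_a\Big).
\]
Here $\D_au_a\in\F^{\alpha,0}$ and $B_\xi h_1\in\F^{\alpha+1,1}$.
Since $w-Q_a\in\U^{0,-1}$ in $\C_a$, the last bracket is in $\F^{\alpha+2,2}+\F^{2\alpha+2,3}\subset\F^{\alpha+1,2}$.
Finally $(1-\sum\chi_a^2)\Err\in\F^{\alpha,0}$, as it is supported where $\omega\approx1$.
So the new error equals some $G\in\F^{\alpha,0}$ modulo $\F^{\alpha+1,2}$.

\emph{Step 2: between the solitons.}
Let $u$ and $f_a$ be given by Lemma \ref{lem:flat} for this $G$. By Lemma \ref{lem:K}, choose $p_a\in\tau^{-\nu}\T^\alpha$ with $\K p=-f$.
By Lemma \ref{lem:point}, $h_2=u+\hh[p]$ belongs to $\U^{\alpha,-1}$.
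Add $p$ to $q$ and $h_2$ to $h$.
By \eqref{eq:Bmap} and \eqref{eq:deltaN}, the last two terms of \eqref{eq:Err} change by elements of $\F^{\alpha+1,2}$.
By \eqref{eq:tails} and \eqref{eq:point}, the first two change by
\[
\Box u+\Box\hh[p]+\sum_a\D_a(p_a/\varrho_a)=-G\qquad\text{modulo }\F^{\alpha+1,2}.
\]
So now $\Err\in\F^{\alpha+1,2}$.

\emph{Step 3: the paths.}
By \eqref{eq:Pi}, $\Pi_a[\Err]\in\tau^{-1}\T^{\alpha+1}$. We solve $\mass\eta_a''=-\Pi_a[\Err]$.
The first integration is from infinity. The second is from infinity if $(1+2\nu)(\alpha+1)>1$, and from a fixed time otherwise.
In both cases $\eta_a\in\tau\T^{\alpha+1}$, and Lemma \ref{lem:path} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ansatz}]
Start from Proposition \ref{prop:start} and apply Proposition \ref{prop:improve} finitely many times. Put $\bar\phi=w\circ\Phi_\xi^{-1}$ and $\bar h=h\circ\Phi_\xi^{-1}$.
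Since $\Phi_\xi$ is the translation by $\xi_a$ on $\C_a(3\kappa)$, the function $\bar\phi$ has the form \eqref{eq:decomp}, and \eqref{eq:an1} holds by construction.
We have $\Box\bar\phi+\bar\phi^5=\Err\circ\Phi_\xi^{-1}$ and $\omega\geq\delta$, so \eqref{eq:an4} holds once $\alpha$ is large.

Apart from $h^0$ and the first $h_1$, all contributions to $h$ lie in $\U^{1,-1}$, and so are $o(R^{-1-\nu}\omega)$.
Thus $|h|\leq CR^{-1-\nu}\omega$ for large $t$, with $C$ independent of the number of iterations.
Together with $h\in\U^{0,-1}$, this gives \eqref{eq:an2} and \eqref{eq:an3}.
\end{proof}

\section{Linear theory}\label{sec:linear}

Let $\bar\phi$ be given by Theorem \ref{thm:ansatz}, and let $P=\Box+5\bar\phi^4$.

\begin{prop}\label{prop:linear}
There is $m_0$, depending on the configuration but not on $N$, with the following property. For every $m\geq m_0$ there are $T_0$ and $C$ such that
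\begin{equation}\label{eq:carleman}
\norm{t^{-m}\psi}_{L^2(\R^{3+1})}\leq C\norm{t^{2-m}P\psi}_{L^2(\R^{3+1})}\qquad\text{for all }\psi\in C_c^\infty(\{t>T_0\}).
\end{equation}
\end{prop}

Until the last line of the proof, implicit constants are independent of $N$, $m$ and $\psi$. The meaning of ``large time'' may depend on $N$ and $m$.
Put $\lambda_a=q_a^2$ and $V_a=5W_{q_a(\tau_a)}(\tilde y_a)^4$. By \eqref{eq:an1}, for large $\tau$,
\begin{equation}\label{eq:par}
\lambda\approx\tau^{-2\nu}=o(\tau),\qquad|\xi|=o(\tau),\qquad|\lambda^{(j)}|+|\xi^{(j)}|\lesssim\lambda\tau^{-j}\quad(j=1,2).
\end{equation}
For $|\tilde y_a|\leq\kappa\tau_a$, \eqref{eq:an3} gives $|\bar h|\lesssim|W_{q_a}(\tilde y_a)|$, and then
\begin{equation}\label{eq:pot}
|5\bar\phi^4-V_a|\lesssim|W_{q_a}(\tilde y_a)|^3|\bar h|\lesssim\tau^{-2}\lambda^2(\lambda+|\tilde y|)^{-2}\leq\tau^{-2}.
\end{equation}
Outside these regions, $\bar\phi^4\lesssim t^{-4-4\nu}\leq t^{-2}$.

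\subsection{Foliation and multiplier}

\begin{lemma}\label{lem:time}
There is a smooth function $s\approx t$ on $\{t>0\}$ that equals $\tau_a$ in a conic neighbourhood of the $a$-th ray, and whose differential $\mathrm ds$ ranges in a compact subset of the cone $\{(p_0,p):p_0>|p|\}$.
\end{lemma}

\begin{proof}
For $v\in\R^3$ let
\[
g_0(v)=\max\Big(g_-,\ \min\big(2,\ \min_a\gamma_a(1-v_a\cdot v)\big)\Big),\qquad g_-=\tfrac12\min_a\gamma_a^{-1}.
\]
Since $\cosh\theta_{ab}>1$, we have $g_0(v)=\gamma_a(1-v_a\cdot v)$ near $v_a$.
Almost everywhere, $(g_0-v\cdot\nabla g_0,\nabla g_0)$ is one of the finitely many vectors $(g_-,0)$, $(2,0)$, $\gamma_a(1,-v_a)$, all of which lie in the cone.
Let $g$ be the convolution of $g_0$ with a nonnegative even mollifier of small radius $\epsilon$, and put $s=t\,g(x/t)$.
Then $\mathrm ds=(g-v\cdot\nabla g,\nabla g)|_{v=x/t}$ lies within $O(\epsilon)$ of the convex hull of these vectors. Also $g=g_0$ near each $v_a$.
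\end{proof}

Let $\Sigma_s$ be the level sets of $s$, with the measure $\mathrm d\sigma$ defined by $\mathrm ds\dd\sigma=\mathrm dt\dd x$. Near the rays, $\mathrm d\sigma=\mathrm dy_a$.
For a compactly supported vector field $J$, the divergence theorem reads
\begin{equation}\label{eq:div}
\frac{\mathrm d}{\mathrm ds}\int_{\Sigma_s}\mathrm ds(J)\dd\sigma=\int_{\Sigma_s}\dv J\dd\sigma .
\end{equation}

Near the $a$-th ray we use the vector field that follows the centre and the scale of the soliton:
\[
X_a=\partial_\tau+\beta\cdot\nabla,\qquad\beta=\xi'+\frac{\lambda'}\lambda\,\tilde y .
\]
It annihilates $\tilde y/\lambda$. With $\tilde\omega=(\lambda+|\tilde y|)/\tau$, we have by \eqref{eq:par}
\begin{equation}\label{eq:beta}
X_aV_a=-2\frac{\lambda'}\lambda V_a,\qquad|\beta|\leq C_0\tilde\omega,\qquad|\partial_\tau\beta|\lesssim\tilde\omega/\tau,
\end{equation}
where $C_0$ depends only on the configuration. Fix $0<\mu<\kappa/4$ so small that
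\begin{equation}\label{eq:mu}
s=\tau_a\ \text{ in }\C_a(3\mu),\qquad C_0\mu\leq1/8,\qquad(8\mu^2)^{-1}\geq4(C_0^2+1).
\end{equation}
Let $\hat\chi_a=\bar\chi(|\tilde y_a|/\mu\tau_a)$ in $\C_a$, extended by zero, and define
\[
B_a=\Sigma_s\cap\C_a\cap\{|\tilde y_a|<\mu s\},\qquad X=\Big(1-\sum_a\hat\chi_a\Big)\partial_t+\sum_a\hat\chi_aX_a,\qquad\V=\sum_a\hat\chi_aV_a .
\]
For large $s$ we have $|\beta|\leq1/2$ on $\supp\hat\chi_a$. So $X$ ranges in a compact subset of the future timelike cone, and $|\partial X|\lesssim s^{-1}$.
Outside the balls $B_a$ we have $|\V|+s|X\V|\lesssim s^{-2}$. By \eqref{eq:pot}, $|5\bar\phi^4-\V|\lesssim s^{-2}$ everywhere.

We now define the quantities to be estimated. Let $Y_\lambda=\lambda^{-3/2}Y(\cdot/\lambda)$ and $Z_a=\bar\chi(2|\tilde y|/\mu\tau)Y_\lambda(\tilde y)$. Writing $\norm\cdot$ for the norm of $L^2(\Sigma_s,\mathrm d\sigma)$, put
\begin{gather*}
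\mathcal Q_a=\int_{B_a}|\nabla\psi|^2-V_a\psi^2,\qquad A_a=\int_{B_a}\psi Z_a,\\
D^2=\int_{\Sigma_s\setminus\bigcup B_a}|\partial\psi|^2+\sum_a\int_{B_a}\big((\partial_\tau\psi)^2+\tilde\omega^2|\nabla\psi|^2\big)+s^{-2}\norm\psi^2,\\
E^2=D^2+\sum_a\big(|\mathcal Q_a|+\lambda_a^{-2}A_a^2\big).
\end{gather*}
Note that $\norm{X\psi}\lesssim D$. The function $f=(\Box+\V)\psi$ satisfies
\begin{equation}\label{eq:f}
\norm f\lesssim\norm{P\psi}+s^{-1}E .
\end{equation}

\subsection{Coercivity}

The weight $\tilde\omega$ allows the zero modes to be controlled by $s^{-2}\norm\psi^2$ alone. The proof uses the IMS localisation formula.

\begin{lemma}\label{lem:coercive}
For large $s$,
\[
\mathcal Q_a\geq\frac1{8\mu^2}\int_{B_a}\tilde\omega^2|\nabla\psi|^2-C\big(s^{-2}\norm\psi^2+\lambda^{-2}A_a^2\big).
\]
\end{lemma}

\begin{proof}
On $B_a$ let $\varphi_1=\cos(\pi|\tilde y|/2\mu s)$ and $\varphi_2=\sin(\pi|\tilde y|/2\mu s)$. Regarding $\mathcal Q=\mathcal Q_a$ as a quadratic form,
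\[
\mathcal Q(\psi)=\mathcal Q(\varphi_1\psi)+\mathcal Q(\varphi_2\psi)-\Big(\frac\pi{2\mu s}\Big)^2\int_{B_a}\psi^2 .
\]
The function $\varphi_1\psi$ vanishes on $\partial B_a$, and $\norm{\varphi_1Y_\lambda-Z_a}_{L^2(B_a)}\lesssim\lambda/s$. So \eqref{eq:spectral}, rescaled, gives
\[
\mathcal Q(\varphi_1\psi)\geq-e_0^2\lambda^{-2}\Big(\int_{B_a}\varphi_1\psi Y_\lambda\Big)^2\geq-C\big(\lambda^{-2}A_a^2+s^{-2}\norm\psi^2\big).
\]
Next, $\varphi_2\geq|\tilde y|/\mu s$ and $V_a\varphi_2^2+|\nabla\varphi_2|^2\lesssim s^{-2}$. Hence
\[
\mathcal Q(\varphi_2\psi)\geq\frac1{2\mu^2s^2}\int_{B_a}|\tilde y|^2|\nabla\psi|^2-Cs^{-2}\norm\psi^2 .
\]
These inequalities give one lower bound for $\mathcal Q(\psi)$. A second one is $\mathcal Q(\psi)\geq\int_{B_a}|\nabla\psi|^2-C\lambda^{-2}\norm\psi^2$.
Average the two with weights $1-\vartheta$ and $\vartheta=\lambda^2/(4\mu^2s^2)\leq1/2$, and use $\tilde\omega^2\leq2(\lambda^2+|\tilde y|^2)/s^2$.
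\end{proof}

\subsection{Eigenvalues}

\begin{lemma}\label{lem:modes}
The quantities $A_a^\pm=A_a'\pm e_0\lambda_a^{-1}A_a$ satisfy $|A_a^\pm|\lesssim E$ and
\[
\Big|(A_a^\pm)'\mp\frac{e_0}{\lambda_a}A_a^\pm\Big|\lesssim s^{-1}E+\norm f .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:par} and the exponential decay of $Y$,
\[
\norm{\partial_\tau^jZ}\lesssim s^{-j}\quad(j=0,1,2),\qquad\norm{(\Delta+V_a-e_0^2\lambda^{-2})Z}\lesssim s^{-2}.
\]
Thus $|A'|\lesssim D$. Since $\partial_\tau^2\psi=(\Delta+V_a)\psi-f$ on $B_a$,
\[
A''=\int\partial_\tau^2\psi\,Z+2\partial_\tau\psi\,\partial_\tau Z+\psi\,\partial_\tau^2Z=e_0^2\lambda^{-2}A+O\big(s^{-1}D+\norm f\big).
\]
The remaining term in $(A^\pm)'$ is $\mp e_0\lambda'\lambda^{-2}A=O(s^{-1}E)$.
\end{proof}

\subsection{Energy estimates}

With $\mathbf g$ the Minkowski metric, of signature $(-,+,+,+)$, let
\[
\mathbb T_{ij}=\partial_i\psi\,\partial_j\psi-\tfrac12\mathbf g_{ij}\big(\partial^k\psi\,\partial_k\psi-\V\psi^2\big),\qquad J^i=-\mathbb T^i{}_jX^j\qquad(0\leq i,j,k\leq3),
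\]
and define $H=\int_{\Sigma_s}\mathrm ds(J)\dd\sigma$ and $I=\int_{\Sigma_s}\psi^2\,\mathrm ds(X)\dd\sigma\approx\norm\psi^2$.

\begin{lemma}\label{lem:energy}
There are constants $C_1,C_2>0$ such that, for large $s$, the function $G=H+C_1s^{-2}I$ satisfies
\[
G+C_2\sum_a\big(|A_a^+|^2+|A_a^-|^2\big)\gtrsim E^2,\qquad|G'|\lesssim s^{-1}E^2+E\norm f .
\]
\end{lemma}

\begin{proof}
Outside the balls, $X$ and $\mathrm ds$ are uniformly timelike, so $\mathrm ds(J)\geq C^{-1}|\partial\psi|^2-Cs^{-2}\psi^2$. The contribution of $B_a$ to $H$ is
\[
\tfrac12\mathcal Q_a+\int_{B_a}\tfrac12(\partial_\tau\psi)^2+\partial_\tau\psi\,\beta\cdot\nabla\psi\ \geq\ \tfrac12\mathcal Q_a+\int_{B_a}\tfrac14(\partial_\tau\psi)^2-C_0^2\tilde\omega^2|\nabla\psi|^2 .
\]
By Lemma \ref{lem:coercive} and \eqref{eq:mu}, this is at least
\[
\tfrac14|\mathcal Q_a|+\int_{B_a}\Big(\tfrac14(\partial_\tau\psi)^2+\tilde\omega^2|\nabla\psi|^2\Big)-C\big(s^{-2}\norm\psi^2+\lambda^{-2}A_a^2\big).
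\]
Since $2e_0A_a/\lambda_a=A_a^+-A_a^-$, the first claim holds for large $C_1,C_2$.

For the second claim we use \eqref{eq:div} and
\[
-\dv J=fX\psi+\tfrac12\psi^2X\V+\mathbb T_{ij}\partial^iX^j .
\]
The first term contributes $O(D\norm f)$. Outside the balls, the other two contribute $O(s^{-1}D^2)$. In $B_a$, by \eqref{eq:beta}, they add up to
\[
\frac{\lambda'}\lambda\Big(\tfrac32(\partial_\tau\psi)^2-\tfrac12\big(|\nabla\psi|^2-V_a\psi^2\big)\Big)-\partial_\tau\psi\,\partial_\tau\beta\cdot\nabla\psi .
\]
As $\lambda'/\lambda$ is constant on $B_a$, the integral of this is $O(s^{-1}(D^2+|\mathcal Q_a|))$.
Finally, $\dv(\psi^2X)=2\psi X\psi+\psi^2\dv X$ gives $|I'|\lesssim sD^2$.
\end{proof}

\subsection{Combining the estimates}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Let $M=m-3/2$, and take $T_0$ so large that $e_0/\lambda_a\geq2M/s$ on the support of $\psi$. Consider
\[
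\mathcal H=G+C_2\sum_a\big(|A_a^-|^2-|A_a^+|^2\big).
\]
By Lemmas \ref{lem:modes} and \ref{lem:energy} and by \eqref{eq:f},
\begin{align*}
-s^{2M}\big(s^{-2M}\mathcal H\big)'&\geq\frac{2M}s\mathcal H+\frac{4M}sC_2\sum_a\big(|A_a^+|^2+|A_a^-|^2\big)-C\big(s^{-1}E^2+s\norm{P\psi}^2\big)\\
&\geq\big(C^{-1}M-C\big)s^{-1}E^2-Cs\norm{P\psi}^2 .
\end{align*}
Choose $m_0$ so that $C^{-1}M-C\geq1$ for $m\geq m_0$. This choice does not depend on $N$.
Since $\mathcal H$ has compact support in $s$, integration gives
\[
\int s^{-2M-3}\norm\psi^2\dd s\leq\int s^{-2M-1}E^2\dd s\leq C\int s^{-2M+1}\norm{P\psi}^2\dd s .
\]
As $s\approx t$, this is \eqref{eq:carleman}, with a constant depending on $m$.
\end{proof}

\section{Non-linear theory}\label{sec:nonlinear}

By Theorem \ref{thm:ansatz} there is $k\geq0$, depending only on $\nu$, such that
\[
\norm{\bar\phi(t)}_{W^{1,\infty}}+\norm{\bar\phi^4(t)}_{W^{1,\infty}}\lesssim t^k .
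\]
Fix an integer $m\geq\max(m_0,\,7k+14,\,2k+7+\nu)$, and then take $N=m+4$.
For $T>T_0$ let $\mathcal Y_T$ be the space of $f\in C([T,\infty);H^1)$ for which $\norm f_{\mathcal Y}=\sup_{t\geq T}t^{m+1}\norm{f(t)}_{H^1}$ is finite.

\subsection{A right inverse}

\begin{lemma}\label{lem:inverse}
There is a linear map $\mathcal S:\mathcal Y_T\to C([T,\infty);H^2)\cap C^1([T,\infty);H^1)$ with $P\mathcal Sf=f$ and, uniformly in $T$,
\[
\norm{\mathcal Sf(t)}_{H^2}+\norm{\partial_t\mathcal Sf(t)}_{H^1}\lesssim t^{-m+2k+6}\norm f_{\mathcal Y}.
\]
\end{lemma}

\begin{proof}
Let $\Omega=\{t>T\}$. By \eqref{eq:carleman}, the map $t^{2-m}P\varphi\mapsto\int f\varphi$, $\varphi\in C_c^\infty(\Omega)$, is a well defined functional on a subspace of $L^2(\Omega)$, with norm $\lesssim\norm{t^mf}_{L^2(\Omega)}\leq\norm f_{\mathcal Y}$.
It is represented by a unique $g$ in the closure of this subspace.
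Then $\psi=\mathcal Sf:=t^{2-m}g$ depends linearly on $f$, solves $P\psi=f$ in distributions, and satisfies $\norm{t^{m-2}\psi}_{L^2(\Omega)}\lesssim\norm f_{\mathcal Y}$.

Put $F=f-5\bar\phi^4\psi$, so that $\Box\psi=F$ and $\norm{t^{m-2-k}F}_{L^2(\Omega)}\lesssim\norm f_{\mathcal Y}$. We claim that
\[
\psi(t)=-\int_t^\infty\frac{\sin((t'-t)\sqrt{-\Delta})}{\sqrt{-\Delta}}F(t')\dd t' .
\]
Indeed, the difference of the two sides is a free wave in $L^2(\Omega)$. At almost every frequency its spatial Fourier transform is periodic in $t$ and square integrable, hence zero.
It follows that
\[
\norm{\psi(t)}_{H^{j+1}}+\norm{\partial_t\psi(t)}_{H^j}\lesssim\int_t^\infty t'\norm{F(t')}_{H^j}\dd t' .
\]
With $j=0$, this gives $\norm{\psi(t)}_{H^1}\lesssim t^{-m+k+4}\norm f_{\mathcal Y}$. Hence $\norm{F(t)}_{H^1}\lesssim t^{-m+2k+4}\norm f_{\mathcal Y}$, and the case $j=1$ gives the lemma.
\end{proof}

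\subsection{The solution}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $\mathcal M(\psi)=(\bar\phi+\psi)^5-\bar\phi^5-5\bar\phi^4\psi$. The function $\phi=\bar\phi+\mathcal Sf$ solves \eqref{eq:main} if
\begin{equation}\label{eq:fixed}
f=-(\Box\bar\phi+\bar\phi^5)-\mathcal M(\mathcal Sf).
\end{equation}
By \eqref{eq:an4}, the first term on the right has $\mathcal Y$ norm $O(T^{-1})$.
Since $H^2(\R^3)$ is an algebra, Lemma \ref{lem:inverse} gives, for $f_1,f_2$ in the unit ball of $\mathcal Y_T$,
\[
\norm{\mathcal M(\mathcal Sf_1)-\mathcal M(\mathcal Sf_2)}_{H^1}\lesssim t^{3k}\,t^{2(-m+2k+6)}\norm{f_1-f_2}_{\mathcal Y}\leq t^{-m-2}\norm{f_1-f_2}_{\mathcal Y}.
\]
So for large $T$ the right side of \eqref{eq:fixed} is a contraction of the unit ball, and it has a fixed point $f$.
The correction $\psi=\mathcal Sf$ satisfies $\norm\psi_{H^2}+\norm{\partial_t\psi}_{H^1}\lesssim t^{-1-\nu}$.
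By \eqref{eq:an2}, $\norm{\partial_{t,x}\bar h}_{L^2}\lesssim t^{-1/2-\nu+\epsilon}$. With \eqref{eq:an1} and $H^2\subset L^\infty$, this shows that $\phi$ is tame.

It remains to compare the $a$-th term of \eqref{eq:decomp} with $S_a$.
Where the cutoff is not $1$, the first derivatives of both are $O(t^{-1/2-\nu})$ in $L^2$.
Where it is $1$, put $\tau_0=t/\gamma_a$ and $\varrho=\lambda+|\tilde y|$, and note that $S_a=W_{q^0(\tau_0)}(y-\xi^0(\tau_0))$.
We have $|\tau-\tau_0|=|v_a\cdot y|\lesssim t^\epsilon\varrho$. So \eqref{eq:an1} gives
\[
|q(\tau)-q^0(\tau_0)|\lesssim t^{-1-\nu+\epsilon}\varrho,\qquad|\xi(\tau)-\xi^0(\tau_0)|\lesssim t^{-1-2\nu+\epsilon}\varrho .
\]
Therefore
\[
\big|\nabla W_{q(\tau)}(\tilde y)-\nabla W_{q^0(\tau_0)}(y-\xi^0(\tau_0))\big|+\big|\partial_\tau\big(W_{q(\tau)}(\tilde y)\big)\big|\lesssim t^{-1-\nu+\epsilon}\varrho^{-1}.
\]
The right side has $L^2$ norm $O(t^{-1/2-\nu+\epsilon})$ on $\{|\tilde y|\lesssim t\}$.
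Since $\partial_t=\gamma_a\partial_\tau-L_av_a\cdot\nabla_y$ and $\nabla_x=L_a\nabla_y-\gamma_av_a\partial_\tau$, we obtain \eqref{eq:rate}.
\end{proof}

\section{The balancing condition}\label{sec:balance}

\subsection{Necessity}

\begin{proof}[Proof of Theorem \ref{thm:necessity}]
Let $\phi_n(t,x)=n^{1+\nu}\phi(nt,nx)$, define $h_n$ from $h$ in the same way, and put $\delta_n=n^{-1-2\nu}$. Then
\begin{equation}\label{eq:rescaled}
\Box\phi_n+\delta_n^2\phi_n^5=E_n,\qquad|E_n|\lesssim n^{-\epsilon}t^{-3-\nu-\epsilon},\qquad|h_n|\lesssim t^{-1-\nu}.
\end{equation}
Near the $a$-th ray, $\phi_n=Q_n+h_n$, where
\[
Q_n=q_n\big(|y-\xi_n|^2+\delta_n^2q_n^4/3\big)^{-1/2},\qquad q_n(\tau)=n^\nu q(n\tau),\qquad\xi_n(\tau)=\xi(n\tau)/n .
\]
By \eqref{eq:tamepar}, locally uniformly in $\tau>0$, we have $q_n\to c_a\tau^{-\nu}$, $\xi_n\to0$, $|q_n'|+|q_n''|\lesssim1$ and $|\xi_n'|+|\xi_n''|\lesssim\delta_n$.
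Write $\varrho_n=\delta_n+|y-\xi_n|$, so that $|Q_n|\lesssim\varrho_n^{-1}$.

\emph{Step 1: the limit is the advanced field.}
Let $g\in C_c^\infty(\{t>0\})$, and let $u$ be the retarded solution of $-\Box u=g$.
For large $t$, $u$ is supported in a shell $\big||x|-t\big|\leq C$, which does not meet the cones $\C_a$. There $|u|\lesssim t^{-1}$, and $\norm u_{L^2}^2+\norm{\partial_tu}_{\dot H^{-1}}^2$ is finite and constant.
Apply Green's identity to $\phi_n$ and $u$ on $\{t<S\}$.
The boundary term is $O(\norm{(h_n,\partial_th_n)(S)}_{\dot H^1\times L^2})$, which tends to $0$ as $S\to\infty$ by \eqref{eq:tameh}. Hence
\[
\int\phi_ng=\int(\delta_n^2\phi_n^5-E_n)\,u .
\]
Now let $n\to\infty$. By \eqref{eq:rescaled} and $\nu>-1/2$, the term $E_n$ and the large time part of the integral contribute $o(1)$.
On compact sets, the terms of $\delta_n^2\phi_n^5$ that contain $h_n$ are $O(\delta_n^2\int\varrho_n^{-4})=O(\delta_n)$ in $L^1$.
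Finally, $\delta_n^2Q_n^5$ has integral $4\pi q_n$ in $y$ and concentrates on the ray.
Thus $\delta_n^2\phi_n^5$ converges to $\sum_a4\pi c_a\tau_a^{-\nu}$ times the Dirac mass in $y_a$, and in the sense of distributions
\[
\phi_n\to\phi_\infty:=\sum_a\frac{c_a(\tau_a+r_a)^{-\nu}}{r_a}.
\]
In $\C_a(\kappa)$ we have $Q_n\to c_a\tau^{-\nu}/r$ in $L^2_{\mathrm{loc}}$. So there $h_n$ converges weakly-$*$ in $L^\infty_{\mathrm{loc}}$ to $h_\infty=\phi_\infty-c_a\tau^{-\nu}/r$.
This function is locally Lipschitz, and by \eqref{eq:ray}
\begin{equation}\label{eq:value}
h_\infty(\tau,0)=\tau^{-1-\nu}\big(\A(\nu)c-\nu c\big)_a .
\end{equation}

\emph{Step 2: testing with the scaling mode.}
Let $Z_n$ be the derivative of $Q_n$ with respect to the parameter $q_n$.
Then $(\Delta+5\delta_n^2Q_n^4)Z_n=0$, and $Z_n\to1/r$ in $L^2_{\mathrm{loc}}$ and in $C^1$ away from the ray. Moreover,
\[
|Z_n|\lesssim\varrho_n^{-1},\qquad|\partial_\tau Z_n|+|\partial_\tau^2Z_n|\lesssim\delta_n\varrho_n^{-2}.
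\]
Take $\zeta\in C_c^\infty((1,2))$ and $\chi(y)=\bar\chi(4|y|/\kappa)$, and test \eqref{eq:rescaled} with $\zeta(\tau)\chi(y)Z_n$.
Using $\Delta Q_n+\delta_n^2Q_n^5=0$ and the equation for $Z_n$, we get
\[
\int h_n\zeta\,[\Delta,\chi]Z_n-\int\phi_n\,\partial_\tau^2(\zeta\chi Z_n)=O\Big(n^{-\epsilon}+\delta_n^2\int\varrho_n^{-4}\Big)=o(1).
\]
The terms in which $\partial_\tau$ falls on $Z_n$ are $O(\delta_n|\log\delta_n|)$. So in the limit
\begin{equation}\label{eq:limit}
\int h_\infty\,\zeta\,[\Delta,\chi]\frac1r=\int\phi_\infty\,\zeta''\,\frac\chi r .
\end{equation}
On the other hand, $\Delta h_\infty=\partial_\tau^2\phi_\infty$ for $r>0$.
Green's formula on $\{r>r_0\}$, with $r_0\to0$, shows that the left side of \eqref{eq:limit} equals the right side plus $4\pi\int\zeta(\tau)h_\infty(\tau,0)\dd\tau$.
Since $\zeta$ is arbitrary, \eqref{eq:value} vanishes for every $a$.
\end{proof}

\subsection{Balanced configurations}

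\begin{proof}[Proof of Theorem \ref{thm:config}]
a) For real $\nu$, the matrix $\A(\nu)$ is symmetric, with zero diagonal and positive off-diagonal entries.
By the Perron--Frobenius theorem, its largest eigenvalue $\rho(\nu)$ is positive and simple, and it is the only one with a positive eigenvector.
The function $\rho$ is continuous and decreasing. So $\rho(\nu)=\nu$ has exactly one solution, and this solution is positive.

b) For $c_1=-c_2$, the condition reads $-\nu e^{\nu\theta_{12}}\sinh\theta_{12}=1$. The left side vanishes at $\nu=0$ and exceeds $1$ at $\nu=-1/2$.

c) For $K=2$ and $K=3$, the determinant of $\A(0)$ is $-\A(0)_{12}^2$ and $2\A(0)_{12}\A(0)_{13}\A(0)_{23}$, respectively. Neither vanishes.

For $K\geq4$, identify $v_a$ with the point $p_a=\gamma_a(1,v_a)$ of the unit hyperboloid $\mathbb H^3$, so that $\theta_{ab}$ is the hyperbolic distance.
Put $F(p,c)=\A(0)c$. Call a zero of $F$ \emph{regular} if the points are distinct, the charges are nonzero, and $\mathrm dF$ is onto $\R^K$.
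We show by induction that regular zeros exist.

For $K=4$, take the points $(\sqrt{2+u},\pm1,\pm\sqrt u,0)$ with $u>0$, and let $c_a$ be the sign of the third coordinate.
With $g(u)=(4u(1+u))^{-1/2}$, we find
\[
F=\big(g(1)-g(u)-g(1+u)\big)c .
\]
The bracket has positive derivative and increases from $-\infty$ to $g(1)>0$, so it has a zero.
At that zero, the other three eigenvalues of $\A(0)$ are $2g(1)$, $-2g(u)$ and $-2g(1+u)$.
So the range of $\partial_cF$ is $c^\perp$, while $\partial_uF$ is a nonzero multiple of $c$. The zero is regular.

Given a regular zero with $K$ points, let
\[
U(p)=\sum_a\frac{c_a}{\sinh\operatorname{dist}(p,p_a)} .
\]
This solves $\Delta_{\mathbb H^3}U+U=0$ on the connected set $\mathbb H^3\setminus\{p_1,\dots,p_K\}$.
Since $F=0$, the charges have both signs, and hence so does $U$.
Choose a ball in $\{U>0\}$ whose closure avoids the $p_a$ and contains a zero $p_*$ of $U$. In this ball $U$ is superharmonic, so Hopf's lemma gives $\nabla U(p_*)\neq0$.

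Adding the point $p_{K+1}=p_*$ with charge $c_{K+1}=0$ gives a zero of the map $F$ for $K+1$ points.
While $c_{K+1}=0$, the first $K$ components of this map do not depend on $p_{K+1}$, and the last one is $U(p_{K+1})$.
So the differential with respect to the variables other than $c_{K+1}$ is onto.
The implicit function theorem now gives regular zeros with $c_{K+1}\neq0$ small.
\end{proof}

\end{document}
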